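\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Sign changes and pair correlation]{Sign changes and Montgomery's pair correlation conjecture \\ in short windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Montgomery's pair correlation conjecture predicts that every interval contains a positive proportion of the normalized differences between zeros of the Riemann zeta-function. Far from the origin, the bounds of Gallagher confirm this only for intervals of length greater than $1$, while the Alternative Hypothesis would make it false for some intervals of each length less than $1/2$. Assuming the generalized Riemann hypothesis, we prove it for all intervals of length $2/3+\varepsilon$ that lie to the right of $(9\varepsilon)^{-1/2}$, uniformly in their position. We detect zeros by sign changes of Hardy's function rather than by bandlimited minorants. The resulting Hermitian form is governed by the kernel of the sine process conditioned to have a point at the origin, dilated by the factor $3/2$.
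\end{abstract}

\maketitle

\section{Introduction}

\subsection{Montgomery's pair correlation conjecture}
Throughout the paper we assume the generalized Riemann hypothesis (GRH) for Dirichlet $L$-functions. A proof of it has been announced by Alp\"oge and Claude (see \cite{Banks}), but we keep it as a hypothesis. Write $\frac12+i\gamma$ for the non-trivial zeros of $\zeta(s)$, repeated according to multiplicity, and let $N(T)\sim T\log T/(2\pi)$ count those with $0<\gamma\le T$. Put
\[
N(\beta,T):=\#\Big\{(\gamma,\gamma')\ :\ 0<\gamma,\gamma'\le T,\ \ 0<\gamma'-\gamma\le \frac{2\pi\beta}{\log T}\Big\},\qquad S(x):=\frac{\sin \pi x}{\pi x}.
\]
Montgomery \cite{M} conjectured that, for fixed $0<a<b$,
\begin{equation}\label{PCC}
N(b,T)-N(a,T)\sim N(T)\int_a^b\big(1-S(x)^2\big)\,\d x \qquad (T\to\infty).
\end{equation}
His evidence was an evaluation of the form factor $F(\alpha,T)$, the Fourier transform of the distribution of these differences, for $|\alpha|<1$. Beyond this range there are only inequalities. Goldston, Gonek, \"Ozl\"uk, and Snyder \cite{GGOS} obtained the lower bound $\frac32-|\alpha|$ under GRH. Carneiro, Milinovich, and Ramos \cite{CMR}, improving on \cite{CCChiM}, placed the long averages of $F(\alpha,T)$ between $0.9303$ and $1.3208$.

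\subsection{Pairs of zeros in short windows}
Those averages are known to have the conjectured order of magnitude. Here we ask the same of \eqref{PCC} itself: for which windows $(a,b]$ do we have
\begin{equation}\label{order}
N(b,T)-N(a,T)\asymp N(T)\,?
\end{equation}
The upper bound follows from Montgomery's theorem, so the issue is the lower bound.

Using Beurling--Selberg functions, Gallagher \cite{Ga} (for $2\beta\in\mathbb N$) and Carneiro, Chandee, Littmann, and Milinovich \cite{CCLM} (for all $\beta$) showed that the limit points of $N(\beta,T)/N(T)$ lie between $\beta-1+O(1/\beta)$ and $\beta+O(1/\beta)$. For large $a$ this gives \eqref{order} when $b-a\ge1+\varepsilon$, and nothing when $b-a\le1-\varepsilon$. It is also shown in \cite{CCLM} that, as $\beta\to\infty$, other bandlimited majorants and minorants cannot narrow the gap between these two bounds. Windows that begin at the origin are better understood, through the study of small gaps; see \cite{BGMM, CGL} and the recent works \cite{BH, DPC}, which reach one half of the mean spacing.

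In the opposite direction, the Alternative Hypothesis puts almost all normalized differences near $\frac12\mathbb Z$. It has not been refuted, and it is compatible with the known bandlimited correlations of every order \cite{LR}. Under it, \eqref{order} fails for infinitely many windows of each length less than $\frac12$. Our main result covers two thirds of the distance from the length $1$ to this obstruction.

\begin{theorem}\label{main}
Assume GRH and let $0<\varepsilon\le\frac13$. There is $\delta>0$ such that, for $T\ge T_0(\varepsilon)$, one has
\[
N\big(\beta+\tfrac23+\varepsilon,\,T\big)-N(\beta,T)\ \ge\ \delta\,N(T)
\]
for every $\beta$ with $(9\varepsilon)^{-1/2}\le\beta\le T$.
\end{theorem}

For a fixed window there is a more precise criterion. It involves
\[
K(x,y):=S(x-y)-S(x)S(y),
\]
the correlation kernel of the sine process conditioned to have a point at the origin. Its diagonal $K(x,x)$ is the density in \eqref{PCC}.

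\begin{theorem}\label{kernel}
Assume GRH, and let $0<a<b$ satisfy $K\big(\frac32a,\frac32b\big)<0$. Then, for large $T$, there are $\gg_{a,b}N(T)$ ordinates $0<\gamma\le T$ for which $\zeta(s)$ has a zero of odd order whose ordinate $\gamma'\le T$ satisfies
\[
a<(\gamma'-\gamma)\frac{\log T}{2\pi}<b.
\]
In particular, \eqref{order} holds.
\end{theorem}

The length that is required approaches $\frac23$ quickly as the window moves away from the origin.

\begin{corollary}\label{cor}
Assume GRH. For large $T$, and uniformly for $1\le\beta\le T$, one has
\[
N(\beta+0.69,\,T)-N(\beta,T)\gg N(T).
\]
\end{corollary}

\noindent{\sc Remark.} These results fall short of \eqref{PCC}. They give the order of magnitude, with constants that we do not compute, and they do not evaluate $F(\alpha,T)$ for any $\alpha>1$.

\subsection{The method and related work}
Let $Z(t)$ be Hardy's function and let $M$ be a mollifier of length $T^\theta$. We sum $|M|^2$ times the product of the values of $Z$ at the two ends of the window, as $\gamma$ runs over the ordinates. If the sum is negative, some windows contain a sign change. The main term is a Hermitian form in the profile of $M$. We find a factorization of this form which shows that it degenerates when $K\big((1+\theta)a,(1+\theta)b\big)=0$. In this sense the mollifier raises Montgomery's bandwidth from $1$ to $1+\theta$, and every $\theta<\frac12$ is admissible.

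The ingredients have a long history. Detecting zeros through $Z(t)Z(t+h)$ goes back to Atkinson \cite{At}. Discrete mollified moments with $\theta<\frac12$ were introduced by Conrey, Ghosh, and Gonek \cite{CGG89, CGG98}; see also \cite{BHB, HLZ, Xu}, and \cite{S96} for their use in problems on gaps. For a fixed window our mean value is of their type, and its proof follows their plan. We give it in full because we need complex profiles and unbounded shifts. To pass from a negative sum to a positive proportion we use the method of Soundararajan \cite{S09} and Harper \cite{Ha} for bounding moments. The factorization, and its application to pair correlation at all distances, appear to be new.

\subsection{Notation}
We write $L=\log T$, $e(x)=e^{2\pi ix}$ and $s=\sigma+it$. The functional equation is $\zeta(s)=\chi(s)\zeta(1-s)$, and $Z(t)=\chi(\frac12+it)^{-1/2}\zeta(\frac12+it)$ is real. The letter $p$ denotes a prime, and $\eta>0$ is a small fixed number. We use freely the standard bounds that GRH gives for Dirichlet $L$-functions, their reciprocals and their logarithmic derivatives; see \cite[Chapter 13]{MV} and \cite[Chapter XIV]{Ti}.

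\section{Sign change framework}\label{Sec2}

Let $0<\theta<\frac12$, and let $\mc W_\theta$ be the class of smooth, compactly supported functions $w:\R\to\mathbb C$ that vanish on $[\theta,\infty)$. Given $w\in\mc W_\theta$ and $0<a<b$, set $c=b-a$, $h=2\pi b/L$, and
\[
M(s):=\sum_{k\ge1}\frac{\mu(k)}{k^s}\,w\Big(\frac{\log k}{L}\Big),\qquad
Y(t):=Z\Big(t-\frac{2\pi c}{L}\Big)\,Z(t)\,\big|M(\tfrac12+it)\big|^2 .
\]
If $Y(\gamma+h)<0$, then $Z$ has a zero of odd order strictly between $\gamma+2\pi a/L$ and $\gamma+2\pi b/L$. Fix a smooth $\Phi\ge0$, supported in $[\frac12,1]$ and of integral $1$, and define
\[
\mc S:=\frac{2\pi}{TL}\sum_\gamma\Phi\Big(\frac{\gamma+h}{T}\Big)\,Y(\gamma+h).
\]
The length $c$ and the function $w$ are always fixed, and $a\le T$. Thus $h\le T/4$ for large $T$.

\subsection{The Hermitian form}
Let $\mc H_\theta$ be the space of absolutely continuous functions $v:[0,\theta]\to\mathbb C$ with $v'\in L^2$ and $v(\theta)=0$, normed by $\|v'\|_2$. The restrictions of functions in $\mc W_\theta$ are dense in it. Put
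\[
D_av:=v'+2\pi ia\,v,\qquad U_a(u):=e\big(a(u+\tfrac12)\big)-S(a).
\]
The map $D_a:\mc H_\theta\to L^2[0,\theta]$ is a bijection. Integrals without limits are over $[0,\theta]$. Define a continuous sesquilinear form on $\mc H_\theta$ by
\begin{equation}\label{Qdef}
\mc Q(v_1,v_2):=\int U_a\,D_av_1\ \overline{\int U_b\,D_bv_2}\ +\ K(a,b)\left\{\int D_av_1\,\overline{D_bv_2}\ +\int D_av_1\ \overline{\int D_bv_2}\right\}.
\end{equation}
We need a second expression for it. Let
\[
\Delta:=\iint_{\substack{t_1,t_2\ge0\\ t_1+t_2\le1}}e\big(a(\tfrac12-t_1)+b(\tfrac12-t_2)\big)\,\d t_1\,\d t_2 .
\]
Integrating in either variable, and noting that $\overline\Delta$ is the integral over the other half of the unit square, we get
\begin{equation}\label{Delta}
-2\pi ia\,\Delta=S(c)-e^{\pi ia}S(b),\qquad -2\pi ib\,\Delta=S(c)-e^{\pi ib}S(a),\qquad 2\re\Delta=S(a)S(b).
\end{equation}

\begin{lemma}\label{expand}
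For $v\in\mc H_\theta$ write $v_0=v(0)$, $I=\int v$ and $H=\int D_av\,\overline{D_bv}$. Then
\begin{equation}\label{Qexp}
\mc Q(v,v)=K(a,b)\re H+C\,|v_0|^2+4\pi^2ab\,\Big\{S(c)|I|^2+2\re\big(\Delta\, v_0\overline I\big)\Big\},
\end{equation}
where $C=\cos\pi c+S(c)-S(b)\cos\pi a-S(a)\cos\pi b$. In particular, $\mc Q$ is Hermitian.
\end{lemma}

\begin{proof}
Put $A=v_0-2\pi iaI$ and $B=v_0-2\pi ibI$. Then $\int D_av=-A$ and $\int U_aD_av=S(a)A-e^{\pi ia}v_0$, and likewise for $b$. Hence
\[
\mc Q(v,v)=K(a,b)H+e^{-\pi ic}|v_0|^2-e^{\pi ia}S(b)\,v_0\overline B-e^{-\pi ib}S(a)\,\overline{v_0}A+S(c)A\overline B .
\]
By \eqref{Delta}, the coefficients of $|I|^2$, $v_0\overline I$ and $\overline{v_0}I$ are those in \eqref{Qexp}. Integration by parts gives $\im H=\pi c|v_0|^2$. Once this is included, the coefficient of $|v_0|^2$ has real part $C$ and imaginary part
\[
\pi c\,K(a,b)-\sin\pi c+\pi c\,S(a)S(b)=0. \qedhere
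\]
\end{proof}

The next lemma explains the dilation in Theorem \ref{kernel}.

\begin{lemma}\label{negative}
Suppose that $K(\frac32a,\frac32b)<0$ and $K(a,b)\ne0$. Then there are $\theta<\frac12$ and $v\in\mc H_\theta$ with $\mc Q(v,v)<0$.
\end{lemma}

\begin{proof}
If $K(a,b)<0$, take a smooth $v\ne0$ with $I=0$, supported in a very short subinterval of $(0,\theta)$. Then $\|v\|_2$ is much smaller than $\|v'\|_2$, so $\re H>0$, and \eqref{Qexp} is negative.

Now let $K(a,b)>0$. By continuity there is $\lambda\in(1,\frac32)$ with $K(\lambda a,\lambda b)=0$. Put $\theta_0=\lambda-1$ and choose $\theta\in(\theta_0,\frac12)$. Set
\[
m=\frac1\lambda\int_0^{\theta_0}\overline{U_b},\qquad g=\overline{U_b}-m,\qquad\text{so that}\qquad \int_0^{\theta_0}g=m .
\]
We have $\int_{-1}^0U_a=\int_{-1}^0U_b=0$ and $\int_{-1}^0U_a\overline{U_b}=K(a,b)$. Therefore
\begin{equation}\label{key}
K(a,b)+\int_0^{\theta_0}U_a\,g=\int_{-1}^{\theta_0}U_a\overline{U_b}-\frac1\lambda\int_{-1}^{\theta_0}U_a\int_{-1}^{\theta_0}\overline{U_b}=\lambda\,e^{-\pi ic\theta_0}K(\lambda a,\lambda b)=0 .
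\end{equation}
For the second equality, note that the middle expression is unchanged when constants are added to $U_a$ and $U_b$, and that $[-1,\theta_0]$ has length $\lambda$.

Define $v_1\in\mc H_\theta$ by $D_av_1=g\,\mathbf 1_{[0,\theta_0]}$. It vanishes on $[\theta_0,\theta]$. By \eqref{Qdef} and \eqref{key}, every $v_2\in\mc H_\theta$ satisfies
\[
\mc Q(v_1,v_2)=K(a,b)\int\Big(-\overline{U_b}+g\,\mathbf 1_{[0,\theta_0]}+m\Big)\overline{D_bv_2}=-K(a,b)\int_{\theta_0}^{\theta}g\,\overline{D_bv_2}.
\]
In particular $\mc Q(v_1,v_1)=0$. Choose $v_2$ with $D_bv_2=g\,\mathbf 1_{[\theta_0,\theta]}$. Since $U_b$ is not constant on any interval, $\mc Q(v_1,v_2)<0$. As $\mc Q$ is Hermitian, $v=v_1+\tau v_2$ has the required property for small $\tau>0$.
\end{proof}

\subsection{Two analytic inputs}
The following propositions are proved in Sections \ref{Sec3} and \ref{Sec4}.

\begin{proposition}\label{mean}
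Assume GRH, fix $0<\theta<\frac12$, $w\in\mc W_\theta$ and $c>0$, and let $T\to\infty$.
\begin{itemize}
\item[(i)] If $a$ is fixed, then $\mc S\to\mc Q(v,v)$, where $v(u)=w(u)e(-bu)$.
\item[(ii)] If $a=a(T)\to\infty$ and $a\le T$, then
\[
\mc S\to S(c)\re\int(w'-2\pi ic\,w)\,\overline{w'}\ +\ |w(0)|^2\cos\pi c .
\]
\end{itemize}
\end{proposition}

\noindent{\sc Remark.} As $a,b\to0$, the quotient $\mc Q(v,v)/(4\pi^2ab)$ tends to $|\frac12v_0+I|^2+\frac1{12}\big(|v_0|^2+\int|v'|^2\big)$. This is the known main term for the mollified mean square of $\zeta'$ over the zeros \cite{CGG98, BHB}.

\begin{proposition}\label{spread}
Assume GRH, and fix $\theta$, $w$ and $c$ as above. Let $\Omega$ be any collection of ordinates $\gamma$ with $T/2\le\gamma+h\le T$. Then, uniformly for $a\le T$,
\[
\sum_{\gamma\in\Omega}|Y(\gamma+h)|\ll TL\,\Big(\frac{\#\Omega}{TL}\Big)^{1/9}+T^{3/4}.
\]
\end{proposition}

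Apply this to the collection $\Omega$ of all such ordinates with $Y(\gamma+h)<0$. We obtain the implication
\begin{equation}\label{principle}
\mc S\ \text{has a negative limit}\quad\Longrightarrow\quad N(b,T)-N(a,T)\ge\#\Omega\gg N(T).
\end{equation}

\subsection{Proof of Theorem \ref{kernel}}
The function $K(a,\cdot)$ is analytic and $K(a,a)>0$. After decreasing $b$ slightly we may therefore assume that $K(a,b)\neq0$. By Lemma \ref{negative} and density, there is $w\in\mc W_\theta$, with $\theta<\frac12$, for which the limit in Proposition \ref{mean}(i) is negative. The ordinates counted in \eqref{principle} have the stated property. \qed

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
Let $(c,a_0)$ be $\big(\frac23+\varepsilon,(9\varepsilon)^{-1/2}\big)$ for the theorem and $(0.69,1)$ for the corollary. There are three steps.

\medskip

\noindent{\it Step 1: The sign of the kernel.} For $a\ge a_0$ and $b=a+c$ we have
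\[
K\big(\tfrac32a,\tfrac32b\big)\le S\big(\tfrac32c\big)+\frac{4}{9\pi^2ab}.
\]
In the first case $S(\frac32c)=-\sin(\frac32\pi\varepsilon)/\big(\pi(1+\frac32\varepsilon)\big)\le-2\varepsilon/\pi$, and the last term is less than $4\varepsilon/\pi^2$. In the second case $S(1.035)<-0.033$, and the last term is less than $0.027$. So the kernel is negative in both cases.

\medskip

\noindent{\it Step 2: Distant windows.} Since $\frac23<c\le1$, we can choose $0<\theta<\frac12$ with $1<c(1+\theta)<2$. For $w(u)=e^{\pi icu}\sin\big(\pi c(\theta-u)\big)$, the expression in Proposition \ref{mean}(ii) equals
\begin{equation}\label{far}
\sin(\pi c)\sin(\pi c\theta)\cos(\pi c\theta)+\cos(\pi c)\sin^2(\pi c\theta)=\sin(\pi c\theta)\,\sin\big(\pi c(1+\theta)\big)<0 .
\end{equation}
By density it is also negative for some $w\in\mc W_\theta$.

\medskip

\noindent{\it Step 3: Conclusion.} Suppose the assertion fails. Then there is a sequence $T\to\infty$, with numbers $\beta=\beta(T)\in[a_0,T]$, along which $N(\beta+c,T)-N(\beta,T)=o(N(T))$. We may assume that $\beta$ tends to infinity or to a finite limit $a\ge a_0$. The first case contradicts Step 2 and \eqref{principle}. In the second, Step 1 and continuity give $a<a'<b'<a+c$ with $K(\frac32a',\frac32b')<0$. The interval $(a',b')$ eventually lies in $(\beta,\beta+c]$, which contradicts Theorem \ref{kernel}. \qed

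\medskip

\noindent{\sc Remark.} The threshold in \eqref{far} is $c=1/(1+\theta)$. It is Gallagher's length at $\theta=0$, and it would be the spacing of the Alternative Hypothesis at $\theta=1$. Our proofs of both propositions require $\theta<\frac12$.

\section{The mean value: proof of Proposition \ref{mean}}\label{Sec3}

Put $\alpha=-2\pi ic/L$, $\sigma_1=\frac12+\eta$, and $\overline M(s)=\overline{M(\overline s)}=\sum_k\overline{m_k}\,k^{-s}$. Let
\[
W(z)=\int_\R w(u)e^{zu}\,\d u,\qquad W^*(z)=\int_\R\overline{w(u)}e^{zu}\,\d u .
\]
These functions are entire and decay rapidly on vertical lines. On any such line,
\begin{equation}\label{mellin}
w(u)=\frac1{2\pi i}\int W(z)e^{-zu}\,\d z,\qquad \overline{w(u)}=\frac1{2\pi i}\int W^*(z')e^{-z'u}\,\d z'.
\end{equation}
For a function $k(z,z')$ of polynomial growth we write
\[
\langle k\rangle:=\frac1{(2\pi i)^2}\int_{\re z=1}\int_{\re z'=1}W(z)W^*(z')\,k(z,z')\,\d z'\,\d z .
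\]
The proof has five steps.

\medskip

\noindent{\it Step 1: From zeros to integrals.} Consider
\[
\mc Y(s):=\chi(s+\alpha)^{-1/2}\chi(s)^{1/2}\,\zeta(s+\alpha)\,\zeta(1-s)\,M(s)\,\overline M(1-s)
\]
in the region $|\sigma-\frac12|\le\eta$, $T/2\le t\le T$. There it is holomorphic and $\ll T^{O(\eta)}$. Since $\mc Y(\frac12+it)=Y(t)$ is real, $\mc Y(1-\overline s)=\overline{\mc Y(s)}$. Let $G(s)=\mc Y(s)\frac{\zeta'}{\zeta}(s-ih)$. The partial fraction expansion of $\zeta'/\zeta$ shows that the area integral of $|G|$ over the region is $\ll T^{1+O(\eta)}$. The weight $\Phi(t/T)$ has gradient $O(1/T)$, so the Cauchy--Green formula gives
\[
\sum_\gamma\Phi\Big(\frac{\gamma+h}T\Big)Y(\gamma+h)=\frac1{2\pi}\int_\R\Phi\Big(\frac tT\Big)\big\{G(\sigma_1+it)-G(1-\sigma_1+it)\big\}\,\d t+O\big(T^{O(\eta)}\big).
\]
By the functional equation, $-G(1-\overline s)$ is the conjugate of $\mc Y(s)\big(\frac{\zeta'}\zeta-\frac{\chi'}\chi\big)(s-ih)$. By Stirling's formula,
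\[
-\frac{\chi'}\chi(s-ih)=\log\frac{t-h}{2\pi}+O\Big(\frac1T\Big),\qquad \chi(s+\alpha)^{-1/2}\chi(s)^{1/2}=\Big(\frac t{2\pi}\Big)^{\alpha/2}+O\Big(\frac1T\Big).
\]
Taking real parts, we obtain
\begin{equation}\label{SJ}
\mc S=\frac{2\pi}{T}\re\Big(J_0+\frac{2J_1}{L}\Big)+o(1),
\end{equation}
where, with $s=\sigma_1+it$,
\[
J_j:=\frac1{2\pi}\int_\R\Psi_j\Big(\frac tT\Big)\,\zeta(s+\alpha)\,\zeta(1-s)\,M(s)\,\overline M(1-s)\Big(\frac{\zeta'}\zeta(s-ih)\Big)^j\,\d t .
\]
The weights are $\Psi_1(x)=\Phi(x)(xT/2\pi)^{\alpha/2}$ and $\Psi_0(x)=\Psi_1(x)L^{-1}\log\big((xT-h)/2\pi\big)$. Both tend to $e^{-\pi ic}\Phi$ uniformly, together with all derivatives. We write $\Psi$ for $\Psi_j$, and $\widetilde\Psi$ for its Mellin transform.

\medskip

\noindent{\it Step 2: Additive twists.} Let
\[
\omega(s):=\chi(s)\int_0^\infty\Psi\Big(\frac{2\pi y}T\Big)\,e(-y)\,y^{s-1}\,\d y .
\]
Suppose that $\frac12\le\sigma\le2$ and $|s-1|\ge\frac14$. For $T/4\le t\le3T$, stationary phase and Stirling's formula give $\omega(s)=\Psi(t/T)+O(1/T)$. For $t\notin(T/3,2T)$, integration by parts gives $\omega(s)\ll_A(T+|t|)^{-A}$.

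We replace $\Psi(t/T)$ by $\omega(s)$ on $T/3\le t\le2T$, move this segment to $\sigma=2$, and extend it to the whole line. No pole is crossed, because $h\le T/4$. On the new line we use $\chi(s)\zeta(1-s)=\zeta(s)$ and Mellin inversion. This yields
\begin{equation}\label{twist}
J_j=\sum_{k\le T^\theta}\frac{\overline{m_k}}k\sum_{n\ge1}f_j(n)\,e\Big(-\frac nk\Big)\Psi\Big(\frac{2\pi n}{kT}\Big)+O\big(T^{O(\eta)}\big),
\end{equation}
where $\sum f_j(n)n^{-s}=\zeta(s)\zeta(s+\alpha)M(s)\big(\frac{\zeta'}\zeta(s-ih)\big)^j$.

For $\re z=1$ and $|\nu|\le1/(4L)$, define a multiplicative function $f$ by
\[
B(s)=\prod_pB_p(s)=\sum_{n\ge1}\frac{f(n)}{n^s}:=\frac{\zeta(s)\,\zeta(s+\alpha)\,\zeta(s-ih+\nu)}{\zeta(s+z/L)\,\zeta(s-ih)} .
\]
By \eqref{mellin}, $f_j(n)=\frac1{2\pi i}\int_{\re z=1} W(z)\,\partial_\nu^jf(n)\big|_{\nu=0}\,\d z$. By Cauchy's estimate, applying $\partial_\nu$ to an error term that is uniform in $\nu$ costs a factor $O(L)$.

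\medskip

\noindent{\it Step 3: Non-principal characters.} Only squarefree $k$ occur in \eqref{twist}. Write $d=(n,k)$, $k=dr$ and $n=dn'$, so that $(n',r)=1$ and
\[
e\Big(-\frac nk\Big)=\frac1{\varphi(r)}\sum_{\psi\ (\mathrm{mod}\ r)}\tau(\overline\psi)\,\psi(-n'),\qquad|\tau(\overline\psi)|\le\sqrt r .
\]
The series $\sum_{n'} f(dn')\psi(n')n'^{-s}$ is the quotient defining $B(s)$, with $L(\cdot,\psi)$ in place of $\zeta$, times one local factor for each $p\mid d$. Each of these factors is holomorphic and $O(1)$ for $\sigma\ge\frac12$. If $\psi$ is non-principal, GRH shows that the series is holomorphic and $\ll(T+|t|+|z|)^\eta$ for $\sigma\ge\sigma_1$. The smooth sum over $n'$ has length $rT$, so it is $\ll(rT)^{1/2+\eta}(T+|z|)^\eta$. Hence the non-principal characters contribute
\[
\ll T^{1/2+O(\eta)}\sum_{k\le T^\theta}\frac1k\sum_{r\mid k}r\ll T^{1/2+\theta+O(\eta)}=o(T)
\]
to $J_j$, provided that $\eta$ is small in terms of $\frac12-\theta$.

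\medskip

\noindent{\it Step 4: The principal character.} What remains is \eqref{twist} with $e(-n/k)$ replaced by $\mu(r)/\varphi(r)$, where $r=k/(n,k)$. Comparing Euler factors, we have
\[
\sum_{n\ge1}\frac{\mu(r)}{\varphi(r)}\frac{f(n)}{n^s}=B(s)\prod_{p\mid k}g_p(s),\qquad g_p(s):=1-\frac p{(p-1)B_p(s)} .
\]
We insert the Mellin integral for $\Psi$, apply $\partial^j_\nu$ at $\nu=0$, and move the contour to $\sigma=\sigma_1$. The new line contributes $O(T^{(1+\theta)/2+O(\eta)})$. In the variable $x=L(s-1)$, the poles crossed are among $0$, $2\pi ic$ and $2\pi ib$. Let $\mc C$ be the positively oriented boundary of the union of the discs of radius $\frac12$ about these three points.

On $\mc C$ we use \eqref{mellin} for $\overline{m_k}$, with $\re z'=1$, and put $s'=1+z'/L$. Since $|\re x|\le\frac12$, the sum over $k$ converges absolutely, and
\begin{equation}\label{Jmain}
J_j=\frac T{2\pi}\left\langle\frac1{2\pi i}\oint_{\mc C}\widetilde\Psi(s)\Big(\frac T{2\pi}\Big)^{x/L}\,\frac{\partial_\nu^j\mc D|_{\nu=0}}L\,\d x\right\rangle+o(T),
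\end{equation}
where
\[
\mc D:=B(s)\prod_p\big(1-p^{s-s'}g_p(s)\big)=\zeta(1+s'-s)\,\frac{B(s)}{B(s')}\,\mc A,\qquad
\mc A:=\prod_p\big(1-p^{s-s'}g_p(s)\big)\big(1-p^{s-s'-1}\big)B_p(s').
\]
Suppose that the real parts of $s-1$, $s'-1$, $z/L$ and $\nu$ are at most $\frac1{100}$ in absolute value. Then $g_p(s)=f(p)p^{-s}-p^{-1}+O(p^{-7/4})$, so each factor of $\mc A$ is $1+O(p^{-3/2})$. Thus $\mc A$ is holomorphic and bounded there, whatever the imaginary parts. Each factor equals $1$ when $s=s'$. In \eqref{Jmain} we therefore have $\mc A=1+O(|s-s'|)$ and $\partial_\nu\mc A\ll1$.

For $|\sigma-1|\le\frac18$ we have
\[
\big((s-1)\zeta(s)\big)^{\pm1}\ll(1+|t|)^2,\qquad \frac{\zeta'}\zeta(s)=-\frac1{s-1}+O\big(\log^{1/2}(|t|+2)\big).
\]
It follows that, at $\nu=0$,
\begin{equation}\label{Dlimit}
\frac{\mc D}L=\mc R\,\mc U\mc A,\qquad 
\frac{\partial_\nu\mc D}{L^2}=\mc R\,\mc U\left\{\mc A\,\Big(\frac1{z'-2\pi ib}-\frac1{x-2\pi ib}\Big)+O\Big(\frac{|z'|}{\sqrt L}\Big)\right\},
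\end{equation}
where
\[
\mc R:=\frac{(x+z)\,z'\,(z'-2\pi ic)}{x\,(x-2\pi ic)\,(z'-x)\,(z+z')} .
\]
Here $\mc U$ is a product of seven factors of the shape $((s-1)\zeta(s))^{\pm1}$. It is bounded by a fixed power of $|z|+|z'|+|x|/L$, and it tends to $1$ for fixed $x,z,z'$.

The rapid decay of $\widetilde\Psi$ absorbs the powers of $|x|/L$. Also $\mc R\ll|z||z'|^2/(1+|x|)$ on $\mc C$, and $\widetilde\Psi(1)\to e^{-\pi ic}$. We may thus pass to the limit in \eqref{Jmain} by dominated convergence. In case (ii) the circle about $2\pi ib$ contributes nothing to the limit, and on the rest of $\mc C$ the braces in \eqref{Dlimit} tend to $0$. So $J_1=o(TL)$ in that case.

\medskip

\noindent{\it Step 5: The residues.} In case (i) we translate $x$ by $2\pi ib$ and put
\[
y=-z-2\pi ib,\quad y'=z'-2\pi ib,\quad x_1=-2\pi ia,\quad x_2=-2\pi ib,\quad v(u)=w(u)e(-bu).
\]
In case (ii) we put $y=-z$, $y'=z'$, $x_1=2\pi ic$, $x_2=0$ and $v=w$. Let $P(x)=(x-x_1)(x-x_2)$. By \eqref{SJ}, \eqref{Jmain} and \eqref{Dlimit}, the limit of $\mc S$ is $\re\langle k_0+2k_1\rangle$ in case (i) and $\re\langle k_0\rangle$ in case (ii), where
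\begin{align*}
k_0&=\frac1{2\pi i}\oint\frac{e^{x-(x_1+x_2)/2}\,(x-y)\,P(y')}{P(x)\,(y'-x)\,(y'-y)}\,\d x=S(c)\,\frac{(y-x_1)(x_2-y')}{y'-y}+e^{-\pi ic},\\
k_1&=-\frac1{2\pi i}\oint\frac{e^{x-(x_1+x_2)/2}\,(x-y)\,P(y')}{x\,P(x)\,y'\,(y'-y)}\,\d x=\big(y\Delta-S(c)\big)\frac{P(y')}{y'\,(y'-y)} .
\end{align*}
The contour does not enclose $y'$. In the second line we used that the divided difference of $e^x$ at $0,x_1,x_2$ is $e^{(x_1+x_2)/2}\Delta$.

By \eqref{mellin}, the functions $v(u)$ and $\overline{v(u)}$ are the superpositions of $e^{yu}$ and $e^{-y'u}$ against $W$ and $W^*$. Moreover $(y'-y)^{-1}=\int_0^\infty e^{(y-y')u}\,\d u$. Hence
\[
\langle k_0\rangle=S(c)H+e^{-\pi ic}|v_0|^2,\qquad H=\int(v'-x_1v)\,\overline{(v'-x_2v)},
\]
which proves (ii). In case (i), $H$ is the quantity in Lemma \ref{expand}, and
\[
\langle k_1\rangle=\int\big(\Delta v'-S(c)v\big)\,\Theta,\qquad \Theta(u):=-\overline{v'(u)}-(x_1+x_2)\overline{v(u)}+x_1x_2\int_u^\theta\overline v .
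\]
Since $x_1$ and $x_2$ are purely imaginary, integration by parts gives
\[
2\re\int v\,\Theta=|v_0|^2+x_1x_2|I|^2,\qquad\int v'\,\Theta=-\re H+\frac{x_1+x_2}2|v_0|^2-x_1x_2\,v_0\overline I .
\]
Therefore
\begin{align*}
\re\langle k_0+2k_1\rangle={}&\big(S(c)-2\re\Delta\big)\re H+\Big(\cos\pi c-S(c)+\re\big((x_1+x_2)\Delta\big)\Big)|v_0|^2\\
&-x_1x_2\Big\{S(c)|I|^2+2\re\big(\Delta\,v_0\overline I\big)\Big\}.
\end{align*}
By \eqref{Delta} this is the right-hand side of \eqref{Qexp}, which proves (i). \qed

\section{A positive proportion: proof of Proposition \ref{spread}}\label{Sec4}

\subsection{A mollified third moment}
We must show that the mollified mean square is not carried by a set of density zero. The next lemma does this by Harper's argument \cite{Ha}, with the mollifier inserted.

\begin{lemma}\label{third}
Assume the Riemann hypothesis, and fix $\theta<\frac12$ and $w\in\mc W_\theta$. Then
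\[
\int_{T/8}^{3T}\big|\zeta(\tfrac12+it)\,M(\tfrac12+it)\big|^3\,\d t\ll T .
\]
\end{lemma}

\begin{proof}
All values of $t$ lie in $[T/8,3T]$, and $\zeta$, $M$ without an argument are evaluated at $\frac12+it$. There are four steps.

\medskip

\noindent{\it Step 1: Blocks of primes.} Let $\kappa>0$ be small in terms of $\theta$. Put $\kappa_j=\kappa e^{j-J}$ for $1\le j\le J$, where $J$ is the largest integer with $\kappa_1\ge(\log L)^{-2}$. Set $T_0=1$, $T_j=T^{\kappa_j}$ and $V_j=\kappa_j^{-3/4}$. For $1\le i\le j\le J$ let
\[
P_{i,j}(t):=\sum_{T_{i-1}<p\le T_i}\frac{a_j(p)}{p^{1/2+it}},\qquad a_j(p):=p^{-1/\log T_j}\,\frac{\log(T_j/p)}{\log T_j}.
\]
Soundararajan's inequality \cite{S09}, in the form \cite[Proposition 1]{Ha}, gives
\begin{equation}\label{sound}
\log|\zeta(\tfrac12+it)|\le\re\sum_{i\le j}P_{i,j}(t)+\frac12\log|\zeta(1+2it)|+\frac1{\kappa_j}+O(1)\qquad(1\le j\le J).
\end{equation}
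Here we have rewritten the contribution of the squares of primes by Littlewood's estimate $\re\sum_{p\le L}p^{-1-2it}=\log|\zeta(1+2it)|+O(1)$.

Call the block $i$ good at $t$ if $|P_{i,l}(t)|\le V_i$ for all $l\ge i$. For $0\le j\le J$, let $\mc T_j$ be the set of $t$ at which the blocks $1,\dots,j$ are good and, if $j<J$, the block $j+1$ is not.

\medskip

\noindent{\it Step 2: The set $\mc T_0$.} Let $r=\lfloor(\log L)^2/100\rfloor$. The mean value theorem for Dirichlet polynomials gives $\int_{T/8}^{3T}|P_{1,l}|^{2r}\ll T\,r!\,(2\log L)^r$, while $V_1^2>(\log L)^3/5$. So $\mc T_0$ has measure $\ll TJ\,10^{-r}\ll_ATL^{-A}$. The integrals of $|M|^4$ and of $|\zeta|^{24}$ are $\ll TL^{O(1)}$, by the mean value theorem and by \cite{S09}. H\"older's inequality now gives $\int_{\mc T_0}|\zeta M|^3\ll T$.

Since $\int_{T/8}^{3T}|\zeta(1+2it)|^6\,\d t\ll T$, a second application of H\"older's inequality reduces the lemma to
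\begin{equation}\label{goal}
\sum_{j=1}^JI_j\ll T,\qquad I_j:=\int_{\mc T_j}\frac{|\zeta M|^4}{|\zeta(1+2it)|^2}\,\d t .
\end{equation}

\medskip

\noindent{\it Step 3: A random model.} Let $E_i(z)=\sum_{n\le100V_i}z^n/n!$. Then
\begin{equation}\label{trunc}
|E_i(z)-e^z|\le e^{-100V_i}e^{e|z|}\qquad(z\in\mathbb C).
\end{equation}
Thus $E_i(2P_{i,j})=e^{2P_{i,j}}(1+O(e^{-V_i}))$ when the block $i$ is good, and $\sum_ie^{-V_i}\ll1$. Put $\varrho=(1-2\theta)/4$. Let $\Gamma_J=1$, and for $1\le j<J$ let
\[
\Gamma_j:=\sum_{l>j}\Big|\frac{P_{j+1,l}}{V_{j+1}}\Big|^{2r_j},\qquad r_j:=\Big\lfloor\frac\varrho{\kappa_{j+1}}\Big\rfloor .
\]
Then $\Gamma_j\ge1$ on $\mc T_j$, and \eqref{sound} gives
\[
I_j\ll e^{4/\kappa_j}\int_{T/8}^{3T}|M|^4\,\Gamma_j\prod_{i\le j}|E_i(2P_{i,j})|^2\,\d t .
\]
The integrand is a sum of squared moduli of Dirichlet polynomials. Their length is at most $T$, because $2\theta+\varrho+100\sum_i\kappa_i^{1/4}\le1$ for small $\kappa$. By the mean value theorem, the integral is $\ll T$ times the expectation obtained on replacing the $p^{-it}$ by independent random variables $X_p$, uniform on the unit circle.

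By \eqref{mellin}, in this model $M=\frac1{2\pi}\int_\R W(i\tau)R_\tau\,\d\tau$, where $R_\tau=\prod_{p\le T}(1-X_p\,p^{-1/2-i\tau/L})$. H\"older's inequality in $\tau$ yields
\begin{equation}\label{model}
I_j\ll Te^{4/\kappa_j}\int_\R|W(i\tau)|\ \E\Big[|R_\tau|^4\,\Gamma_j\prod_{i\le j}|E_i(2P_{i,j})|^2\Big]\,\d\tau .
\end{equation}

\medskip

\noindent{\it Step 4: Conclusion.} The expectation factors over the blocks $i\le j$ and the remaining primes $T_j<p\le T$. Let $R_{\tau,i}$ and $R_\tau^*$ be the corresponding parts of $R_\tau$. Let $\sigma_i=\sum_{T_{i-1}<p\le T_i}1/p$, so that $\sigma_1\le2\log L$ and $\sigma_i\le2$ for $i\ge2$. By \eqref{trunc} and independence,
\[
\big\|\big(E_i(2P_{i,j})-e^{2P_{i,j}}\big)R_{\tau,i}^2\big\|_2\ll e^{-100V_i+O(\sigma_i)}\ll e^{-V_i}.
\]
Expanding in powers of each $X_p$, we also have
\[
1\le\big\|e^{2P_{i,j}}R_{\tau,i}^2\big\|_2^2=\prod_{T_{i-1}<p\le T_i}\Big(1+\frac{4\,|a_j(p)-p^{-i\tau/L}|^2}p+O(p^{-2})\Big).
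\]
Now $|a_j(p)-p^{-i\tau/L}|\ll\log p/\log T_j+\min(1,|\tau|\log p/L)$. Hence the blocks $i\le j$ together contribute a factor $\ll(2+|\tau|)^{O(1)}$, which is absorbed by the decay of $W$.

For the remaining primes, $\E|R_\tau^*|^8\ll\kappa_j^{-16}$. This already gives $I_J\ll T$. If $j<J$, then
\[
\E|P_{j+1,l}|^{4r_j}\le(2r_j)!\,2^{2r_j}\le(4r_j)^{2r_j},\qquad \frac{4r_j}{V_{j+1}^{2}}\le\kappa^{1/2},\qquad J-j\le\frac1{\kappa_j}.
\]
By the Cauchy--Schwarz inequality, $\E\big[|R^*_\tau|^4\Gamma_j\big]\ll\kappa_j^{-9}\kappa^{r_j/2}$. Since $r_j\ge\varrho/(2e\kappa_j)$, this is $\ll\kappa_j^{-9}e^{-6/\kappa_j}$ when $\kappa$ is small. Then \eqref{model} gives $I_j\ll Te^{-1/\kappa_j}$, and \eqref{goal} follows.
\end{proof}

\subsection{From integrals to zeros}
We can now prove Proposition \ref{spread}. Shifting the argument of $M$ by $2\pi ic/L$ amounts to replacing $w(u)$ by $w(u)e(-cu)\in\mc W_\theta$. So Lemma \ref{third} and the Cauchy--Schwarz inequality give
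\begin{equation}\label{Y32}
\int_{T/4}^{2T}|Y(t)|^{3/2}\,\d t\ll T .
\end{equation}
Let $\zeta_T(t)=\sum_{n\le T}n^{-1/2-it}$. For $T/8\le t\le3T$ it equals $\zeta(\frac12+it)+O(T^{-1/2})$, by \cite[Theorem 4.11]{Ti}. Put
\[
X(t):=\zeta_T\Big(t-\frac{2\pi c}L\Big)\,\overline{\zeta_T(t)}\,\big|M(\tfrac12+it)\big|^2 .
\]
Then $|Y(t)|=|X(t)|+O(T^{-1/3})$ on $[T/4,2T]$. The function $X$ is a trigonometric polynomial with frequencies in $[-2L,2L]$, and it is $O(T^2)$ on $\R$. Hence $X(u)=L\int_\R X(t)\,g(L(u-t))\,\d t$ for a fixed Schwartz function $g$. Writing $n(t)=\sum_{\gamma\in\Omega}|g(L(\gamma+h-t))|$, we obtain
\begin{equation}\label{sample}
\sum_{\gamma\in\Omega}|Y(\gamma+h)|\ll L\int_{T/4}^{2T}|Y(t)|\,n(t)\,\d t+T^{3/4}.
\end{equation}

Clearly $\int_\R n(t)\,\d t\ll\#\Omega/L$. Fujii's moment bound \cite{Fu} gives $\int_0^{2T}\big(N(t+1/L)-N(t)\big)^4\,\d t\ll T$. By Minkowski's inequality and the decay of $g$, it follows that $\int_\R n(t)^4\,\d t\ll T$, uniformly in $h$. Thus
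\[
\int_\R n(t)^3\,\d t\le\Big(\int_\R n(t)\,\d t\Big)^{1/3}\Big(\int_\R n(t)^4\,\d t\Big)^{2/3}\ll T\,\Big(\frac{\#\Omega}{TL}\Big)^{1/3}.
\]
Apply H\"older's inequality in \eqref{sample}, with exponents $\frac32$ and $3$, and use \eqref{Y32}. This proves Proposition \ref{spread}. \qed

\end{document}
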